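\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\Cin}{C_{\mathrm{in}}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\AAA}{\mathcal{A}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\sk}{\mathsf{s}}
\newcommand{\ck}{\mathsf{c}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\Rp}{Re}
\DeclareMathOperator{\Ip}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Small breathers in two and three dimensions]{Small breathers of nonlinear Klein-Gordon equations in two and three dimensions: non-existence and exponentially small radiation}
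\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Focusing Klein-Gordon equations in the plane and in space have long-lived, almost time-periodic localized states, known as oscillons or pulsons. At small amplitude they are described to all orders by a formal series built on the ground state of the cubic Schr\"odinger equation. We prove that no exact breather lies near this profile for the cubic Klein-Gordon equation, for the sine-Gordon equation, or for an open and dense set of odd analytic nonlinearities. No symmetry of the breather is assumed.

We also find the exact asymptotics of the smallest possible radiating tail, which confirms the law predicted by Fodor, Forg\'acs, Horv\'ath and Mezei. Its exponent is set by a complex singularity of the ground state, and its coefficient is the one-dimensional Stokes constant of Gomide, Guardia, Seara and Zeng. For sine-Gordon that constant vanishes, and we compute the next term, which is produced by the curvature of spherical waves.

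The proof uses no invariant manifolds. It works in Fourier space, where the inner equation becomes a Volterra equation. It also proves the series formula for the Stokes constant conjectured by Gomide, Guardia, Seara and Zeng.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A breather is a nonconstant time-periodic solution of a wave equation that is localized in space. Breathers do not disperse, so any description of the long-time dynamics has to either include them or rule them out. We study this question for
\begin{equation}\label{KG}
\pa_t^2u-\Delta u+u=g(u),\qquad g(u)=\tfrac13u^3+f(u),\qquad x\in\R^d .
\end{equation}
Here $f$ belongs to the Banach space $\mathcal F$ of real series $f(u)=\sum_{j\ge2}f_ju^{2j+1}$ with $\sum|f_j|r_0^{2j+1}<\infty$, for a fixed $r_0>0$. Up to a rescaling of $u$, the choice $f=0$ is the cubic Klein-Gordon equation, and
\begin{equation}\label{sG}\tag{sG}
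g(u)=u-\tfrac1{\sqrt2}\sin(\sqrt2u)
\end{equation}
is the sine-Gordon equation.

On the line, \eqref{sG} has explicit breathers. Segur and Kruskal \cite{SK} argued formally that other equations have no small ones, because of an obstruction that is exponentially small in the amplitude. Gomide, Guardia, Seara and Zeng \cite{GGSZ} made this rigorous for \eqref{KG} with $d=1$. They attached to $f$ a Stokes constant $\Cin(f)$, showed that it is nonzero on an open and dense subset of $\mathcal F$, and excluded small single-bump breathers whenever it is nonzero.

The oscillons of field theory and cosmology, however, live in two and three dimensions \cite{BM,Gl,Fo}. These dimensions are the subject of this paper.

\subsection{Non-existence of small amplitude breathers}

For $d\le3$, let $Q$ be the positive radial solution in $H^1(\R^d)$ of $\Delta Q-Q+Q^3=0$. Put
\[
\omega=\sqrt{1-\e^2},\qquad \tau=\omega t,\qquad U(x)=2\e Q(\e x).
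\]
Equation \eqref{KG} has a formal localized periodic solution, in powers of $\e$, with leading term $U\cos\tau$ \cite{FFHL}. We ask whether a true solution lies behind it. Let $\mathbb B_R$ be the closed ball of radius $R$ centered at the origin, and $\mathbb B_\infty=\R^d$.

\begin{definition}\label{D:osc}
Let $R\le\infty$. A real, continuous, $\frac{2\pi}\omega$-periodic weak solution $u$ of \eqref{KG} on $\mathbb B_R\times\R$ is a \emph{$\rho$-oscillon on $\mathbb B_R$} if the function
\[
y\longmapsto\sup_t\big|\e^{-1}u(y/\e,t)-2Q(y)\cos\omega t\big|
\]
has norm at most $\rho$ in $L^2(\mathbb B_{\e R})$ and in $L^\infty(\mathbb B_{\e R})$.
\end{definition}

Thus a $\rho$-oscillon on $\R^d$ is a breather whose rescaled profile is within a fixed distance of the ground state.

\begin{theorem}\label{T:1}
Let $d\in\{2,3\}$. Assume that $\Cin(f)\ne0$, or that $g$ is given by \eqref{sG}. There exist $\rho,\e_0>0$ such that, for $0<\e<\e_0$, equation \eqref{KG} has no $\rho$-oscillon on $\R^d$.

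In particular, this holds for the cubic Klein-Gordon equation, for the sine-Gordon equation, and for all $f$ in an open and dense subset of $\mathcal F$.
\end{theorem}

We make three comments.
\begin{enumerate}
\item The breather is not assumed to be radial, even in time, or exponentially decaying. All small $\e$ are covered.
\item Sine-Gordon, the known exception on the line, is no longer an exception when $d=2,3$.
\item The restriction to the ground state plays the role of the single-bump hypothesis in \cite{GGSZ}. We do not treat breathers modeled on excited states, nonlinearities that are not odd, or zeros of $\Cin$ other than \eqref{sG}.
\end{enumerate}

Most rigorous work on this problem is one-dimensional. Besides \cite{GGSZ}, there are the rigidity results for sine-Gordon in \cite{Ki,De,BMW}, the exclusion of small odd breathers in \cite{KMM}, and the description of small energy breathers in \cite{KM}. In higher dimensions, periodic solutions with slowly decaying tails were constructed in \cite{Sc,MS}, and breathers of a special quasimonochromatic form were excluded in \cite{Ma}. We know of no earlier proof that the exponentially small obstruction is present when $d\ge2$.

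\subsection{Main quantitative results: the size of the radiating tail}

Write $r=|x|$ and
\[
\nu=\tfrac{d-1}2,\qquad \mu_k^2=k^2\omega^2-1,\qquad \mu=\sqrt8=\lim_{\e\to0}\mu_3 .
\]
We call $u$ \emph{symmetric} if $u=\sum_{k\ge1,\ k\text{ odd}}u_k(r)\cos k\tau$. The harmonics $k\ge3$ can carry waves of size $r^{-\nu}$. We measure them by
\begin{equation}\label{E:A}
\AAA_u(R)=R^{\nu}\Big(u_1(R)^2+\sum_{k\ge3}\big(u_k(R)^2+\mu_k^{-2}u_k'(R)^2\big)\Big)^{1/2}.
\end{equation}
Let $P=P_d$ be the blow-up point of $Y(\eta)=Q(i\eta)$, which solves
\begin{equation}\label{E:Y}
Y''+\tfrac{d-1}\eta Y'=Y^3-Y,\qquad Y(0)=Q(0)>1,\quad Y'(0)=0 .
\end{equation}
In terms of the Bessel functions $J_n$, let
\begin{equation}\label{E:I}
I=\tfrac14\Big(\mu J_2(\mu)+2J_3(\mu)-6\sum_{j\ge2}J_{2j+1}(\mu)\Big)\approx0.425 .
\end{equation}
Define
\begin{equation}\label{E:alpha}
\alpha_\e=\begin{cases}
|\Cin|\,(P/\e)^{\nu}\,e^{-2\sqrt2P/\e}&\text{if }\Cin\neq0,\\[2pt]
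\pi(d-1)I\,(P/\e)^{\nu-1}\,e^{-2\sqrt2P/\e}&\text{for \eqref{sG}}.
\end{cases}
\end{equation}

\begin{theorem}\label{T:main}
Under the hypotheses of Theorem \ref{T:1}, there exist $\rho,\e_0,C>0$ such that the following holds for $0<\e<\e_0$, with $R_\e=e^{P/\e}$.
\begin{enumerate}
\item If $R_\e\le R<\infty$, every symmetric $\rho$-oscillon on $\mathbb B_R$ satisfies $\AAA_u(R)\ge(1-C\e^{1/3})\alpha_\e$.
\item There is a symmetric $\rho$-oscillon on $\mathbb B_{R_\e}$ with $\AAA_u(R_\e)\le(1+C\e^{1/3})\alpha_\e$.
\end{enumerate}
\end{theorem}

A law of the form \eqref{E:alpha} was derived by Fodor, Forg\'acs, Horv\'ath and Mezei \cite{FFHM}, by formal matched asymptotics and Borel summation. They also treated sine-Gordon. In their work $\alpha_\e^2$ sets the rate at which an oscillon loses energy. We do not study that slow evolution here.

The last result identifies the constant. The one-dimensional inner equation $\pa_z^2\phi-\pa_\tau^2\phi-\phi+g(\phi)=0$ has a unique formal solution
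\[
\phi=-2\sqrt2\,i\,z^{-1}\sin\tau+O(z^{-3})
\]
in powers of $1/z$ and odd sines of $\tau$. Let $\sum_l\beta_{3,l}z^{-l}$ be the coefficient of $\sin3\tau$ in $-g(\phi)$.

\begin{theorem}\label{T:Stokes}
For every $f\in\mathcal F$,
\begin{equation}\label{E:conj}
\Cin=-\pi\sum_{l\ge3}\frac{i^{l-1}\mu^{l-2}}{(l-1)!}\beta_{3,l},
\end{equation}
and the series converges absolutely. Moreover $\Cin(0)\neq0$.
\end{theorem}

Formula \eqref{E:conj} is the conjecture stated at the end of \cite{GGSZ}.

\subsection{The approach in Fourier space}

In \cite{GGSZ}, a breather is a homoclinic orbit of an autonomous system with $x$ as time, and the limiting orbit is explicit. For $d\ge2$ there is no such system, and $Q$ has no closed form.

We use instead that the cubic term feeds the third harmonic, which radiates at wavenumber $\mu_3$. The Fourier transform of $U$ has size $e^{-P\xi/\e}$ at wavenumber $\xi$. All terms of the formal series have this same size when $\xi$ is of order one. After removing the factor $e^{-P\xi/\e}$, the equation converges to a Volterra equation on $[0,\mu)$ that does not depend on $d$. Its solution has a singularity at $\mu$, whose strength is the obstruction.

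As a formal method, exponential asymptotics in the wavenumber domain is due to Akylas and Yang \cite{AY}, and the use of the Borel plane to Pomeau, Ramani and Grammaticos \cite{PRG}. We make it rigorous by solving the equation up to a distance $O(\e)$ from the resonance. The remaining error is then as small as the obstruction itself, and real-variable estimates finish the proof.

\medskip\noindent{\bf Structure of the paper.} Section \ref{S:desc} states the three intermediate results. They are proved in Sections \ref{S:Q}--\ref{S:match}. Theorems \ref{T:main} and \ref{T:1} are deduced in Sections \ref{S:tails} and \ref{S:non}. Section \ref{S:Stokes} proves Theorem \ref{T:Stokes}.

\section{Description of the proofs}\label{S:desc}

In Sections \ref{S:desc}--\ref{S:match} we allow $d\in\{1,2,3\}$. We use the following known facts \cite{We83,We85,Kw}. The function $Q$ decays exponentially together with its derivatives. Up to symmetries, it is the only maximizer of $\|u\|_4^4/(\|u\|_2^{4-d}\|\nabla u\|_2^d)$. The kernels of
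\[
L_+=-\Delta+1-3Q^2,\qquad L_-=-\Delta+1-Q^2
\]
are spanned by the $\pa_jQ$ and by $Q$, respectively.

We identify a radial function with an even function of $r\in\R$ and use its \emph{one-dimensional} Fourier transform,
\[
u(r)=\int_\R\hat u(\xi)e^{-i\xi r}d\xi .
\]
Multipliers $\chi(D)$ refer to this transform. We have $\widehat{uv}=\hat u*\hat v$ and
\begin{equation}\label{E:T}
\widehat{\Delta u}=-\xi^2\hat u-T\hat u,\qquad Th(\xi)=(d-1)\int_\xi^\infty\eta\,h(\eta)\,d\eta .
\end{equation}
We write $\Pi_ku=u_k$ for the coefficient of $\cos k\tau$, and $|u|_1=\sum_k|u_k|$. Estimates for functions of $\tau$ are meant in this submultiplicative norm unless we say otherwise.

\begin{prop}[Ground state]\label{P:Q}
The number $P$ is finite, and $q=\hat Q$ satisfies
\[
q(\zeta)=e^{-P|\zeta|}\big(\sqrt2+O(\langle\zeta\rangle^{-1})\big),\qquad |q^{(j)}(\zeta)|\le C_je^{-P|\zeta|}\quad(j\ge0).
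\]
\end{prop}

For a series $h(u)=\sum_{n\ge1}h_nu^n$, let $h^*(B)=\sum h_nB^{*n}$, where the convolution acts in $\xi$ only. Functions defined for $\xi\ge0$ are extended by zero, so that $A*B=\int_0^\xi A(\eta)B(\xi-\eta)d\eta$. This formula is also used for complex $\xi$. The \emph{inner equation} in Fourier space is
\begin{equation}\label{E:inner}
(k^2-1-\xi^2)B_k+G_k=0,\qquad G=g^*(B),\qquad B=\sum_{k\text{ odd}}B_k(\xi)\cos k\tau=2\sqrt2\cos\tau+O(\xi^2).
\end{equation}

\begin{prop}[Inner]\label{P:inner}
Problem \eqref{E:inner} has a unique solution holomorphic in $|\xi|<\mu$. It satisfies $|G'(\xi)|_1\le C(1+|\log(\mu-|\xi|)|)$. In particular the limit $K=\lim_{\xi\uparrow\mu}G_3(\xi)$ exists.
\end{prop}

For $k\ge3$, let $r^{-\nu}\sk_k$ be the regular radial solution of $(\Delta+\mu_k^2)u=0$, normalized by
\[
\sk_k=\cos\mu_kr\ \ (d=1),\qquad \sk_k=\sqrt{\pi\mu_kr/2}\,J_0(\mu_kr)\ \ (d=2),\qquad \sk_k=\sin\mu_kr\ \ (d=3).
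\]

\begin{theorem}[Approximate solution]\label{T:app}
Let $f\in\mathcal F$ and $\Theta=(P/\e)^\nu e^{-\mu P/\e}$. For small $\e$ there is a real symmetric function $u^a$ with the following properties, where
\[
\RR=\Delta u^a-\omega^2\pa_\tau^2u^a-u^a+g(u^a),\qquad \MM=\int_0^\infty\RR_3\,\sk_3\,r^\nu dr .
\]
\begin{enumerate}
\item $|u^a-U\cos\tau|_1+|\pa_r(u^a-U\cos\tau)|_1\le C\e^{9/4}\langle\e r\rangle^{-100}$.
\item $|\RR_3|\le Ce^{-\mu P/\e}\langle\e r\rangle^{-100}$ and $\sum_{k\ne3}|\RR_k|\le Ce^{-2.9P/\e}\langle\e r\rangle^{-100}$.
\item $\int_0^\infty|\RR_3|r^\nu dr\le C\Theta$ and $\MM=\pi\Theta\,(K+O(\e^{1/3}))$.
\item For \eqref{sG}, $\int_0^\infty|\RR_3|r^\nu dr\le C\e\Theta$ and $\MM=-\pi\Theta\frac\e P\big(\mu(d-1)I+O(\e^{1/3})\big)$. Moreover $I>0$.
\end{enumerate}
\end{theorem}

Note that $\mu<2.9$. In Section \ref{S:Stokes} we apply this theorem with $d=1$ to obtain
\begin{equation}\label{E:CK}
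\Cin=i\pi K/\mu .
\end{equation}
Hence, in both cases of \eqref{E:alpha},
\begin{equation}\label{E:Malpha}
\int_0^\infty|\RR|_1r^\nu dr\le C\alpha_\e,\qquad |\MM|/\mu_3=(1+O(\e^{1/3}))\,\alpha_\e .
\end{equation}

\section{The singularities of the ground state: Proof of Proposition \ref{P:Q}}\label{S:Q}

\noindent{\bf Positivity.} We use Fourier rearrangement, as in \cite{LS}. Let $Q^\bullet$ be the function whose $d$-dimensional Fourier transform is the modulus of that of $Q$. It is real and radial, it has the same $L^2$ and $\dot H^1$ norms as $Q$, and $\|Q^\bullet\|_4\ge\|Q\|_4$. It is therefore a maximizer, and so $Q^\bullet=Q$. Integrating the transform in $d-1$ variables gives $q\ge0$.

The function $Q$ is analytic at $0$, and $Y(\eta)=Q(i\eta)$ solves \eqref{E:Y}. From $(\eta^{d-1}Y')'=\eta^{d-1}(Y^3-Y)$ we see that $Y$ increases and that $Y'\le\frac\eta d(Y^3-Y)$. Hence $Y''\ge\frac1d(Y^3-Y)$. It follows that $Y$ blows up at a finite point $P$, and that $Y\le C/(P-\eta)$.

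By the Landau--Pringsheim theorem on Laplace transforms of nonnegative functions, $\int qe^{\eta\zeta}d\zeta=Y(\eta)$ for $0\le\eta<P$. So $Q$ is holomorphic in $|\Ip y|<P$, and
\begin{equation}\label{E:Qbound}
|Q(y)|\le Y(|\Ip y|)\le C/(P-|\Ip y|).
\end{equation}
When $|\Rp y|$ is large, we can integrate the differential equation for $Q$ vertically from its small data on the real axis. There $Q$ extends to $|\Ip y|\le P+1$ and decays exponentially.

\medskip\noindent{\bf The singular points on the line $\Ip y=P$.} Let $y_0=x_0+iP$ be a singular point and put $Z_\delta(z)=\delta Q(y_0+\delta z)$. By \eqref{E:Qbound}, this family is normal in $\Ip z<0$ as $\delta\to0$. The function $H=Q'^2-Q^2+\frac12Q^4$ satisfies
\begin{equation}\label{E:H}
H'=-2(d-1)Q'^2/y ,
\end{equation}
so $H(y_0-i\delta)=O(\delta^{-3})$. Every limit $Z$ therefore solves $Z''=-Z^3$ and $Z'^2=-\frac12Z^4$. That is, $Z=0$ or $Z=\pm\sqrt2/(i(z-z_0))$.

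If $Z$ were regular on the segment $[-i,0]$, continuous dependence for the differential equation would continue $Q$ through $y_0$. Thus $Z=\pm\sqrt2/(iz)$. The set of limits is connected, so the sign does not depend on the subsequence. For $y_0=iP$ it is positive.

Consider the probability measures $qe^{\eta\zeta}d\zeta/Y(\eta)$. As $\eta\uparrow P$, the mean of $e^{-ix_0\zeta}$, which is $Q(x_0+i\eta)/Y(\eta)$, tends to $\pm1$. Then $e^{-ix_0\zeta}\to\pm1$ in probability. Hence $Q(nx_0+i\eta)/Y(\eta)\to(\pm1)^n$ for every integer $n$, and all the points $nx_0+iP$ are singular. This forces $x_0=0$.

\medskip\noindent{\bf Asymptotics.} By continuous dependence again, the convergence $Z_\delta\to\sqrt2/(iz)$ at $y_0=iP$ extends to compact subsets of the sector $|\arg(iz)|<\pi$. Consequently, for some $c>0$, the function $Q$ extends to
\[
0\le\Ip y\le P+\min(|\Rp y|,c),\qquad y\ne iP .
\]
With $z=y-iP$, it satisfies $Q\sim\sqrt2/(iz)$ and $Q'=O(z^{-2})$ as $z\to0$ in this region. Now \eqref{E:H} gives $H=O(z^{-3})$. Thus $((1/Q)')^2=-\frac12+O(z)$, and
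\[
Q=\frac{\sqrt2}{iz}+O(1).
\]
For $\zeta\ge1$, move the contour in $q(\zeta)=\frac1{2\pi}\int Qe^{i\zeta y}dy$ to the upper boundary of the region, passing below $iP$ at distance $O(1/\zeta)$. The pole contributes $\sqrt2e^{-P\zeta}$, and the rest is $O(\zeta^{-1}e^{-P\zeta})$. The same contour applied to $y^jQ$ bounds $q^{(j)}$. \qed

\section{The approximate solution: Proof of Theorem \ref{T:app}(1),(2)}\label{S:app}

\subsection{Banach spaces and linear operators}

Let $\kappa\ge4$ be a large parameter and let $\e$ be small in terms of $\kappa$. Until $\kappa$ is fixed, constants are independent of both. For $\xi\ge0$ put
\[
\lambda=\e+\xi,\qquad \varphi(\xi)=(P/\e-\kappa)\xi-\e^{-1/2}(\xi-\mu)_+,\qquad
w_n(\xi)=\frac{\lambda^{n-1}}{(1+\xi)^{n+1}}e^{-\varphi(\xi)},
\]
and extend these functions evenly. The weight $w_n$ corresponds to a pole of order $n$ at $r=iP/\e$. Let $X_n$ be the space of real even functions with finite norm
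\[
\|u\|_n=\max_{j\le m}\big\|w_n^{-1}(\e\pa_\xi)^j\hat u\big\|_{L^\infty}.
\]
Everything in this section holds both for $m=0$ and for $m=100$. For functions of $\tau$ we add the norms of the harmonics. The norms increase with $n$, and Proposition \ref{P:Q} gives, since $\hat U(\xi)=2q(\xi/\e)$,
\begin{equation}\label{E:U}
\|U\|_n\le C\kappa^{n-1},\qquad \tfrac12\le n\le1 .
\end{equation}

\begin{lemma}\label{L:prod}
For $\frac14\le n,n'\le5$ one has $\|uv\|_{n+n'}\le C\|u\|_n\|v\|_{n'}$.
\end{lemma}

\begin{proof}
Derivatives of a convolution can be put on one factor, so we need $w_n*w_{n'}\le Cw_{n+n'}$ at $\xi\ge0$. For $0\le\eta\le\xi$, concavity gives $\varphi(\eta)+\varphi(\xi-\eta)\ge\varphi(\xi)$. The remaining integral is $O(\lambda^{n+n'-1})$ for $\xi\le1$, and $O(\xi^{-2})$ for $\xi\ge1$. At distance $t$ from $[0,\xi]$ we gain a further factor $e^{-Pt/\e}$. This part is at most $C(\e^nw_{n'}+\e^{n'}w_n)\le Cw_{n+n'}$.
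\end{proof}

The first harmonic is governed by $L=-\Delta+\e^2-\frac34U^2$, which is $\e^2L_+$ in the variable $y=\e x$.

\begin{lemma}\label{L:one}
The operator $L$ has an inverse on $X_{17/4}$, and $\|L^{-1}F\|_{9/4}\le C\|F\|_{17/4}$.
\end{lemma}

\begin{proof}
For $h(\zeta)=\hat v(\e\zeta)$, the equation $Lv=F$ reads
\begin{equation}\label{E:h}
h=\mathcal Kh+\frac{\hat F(\e\zeta)}{\e^2(1+\zeta^2)},\qquad \mathcal Kh=\frac{3q*q*h-Th}{1+\zeta^2}.
\end{equation}
The operator $\mathcal K$ is compact on the space $Z$ of even functions in $e^{-P|\zeta|/4}L^\infty$. An element of $\ker(1-\mathcal K)$ gives a radial solution of $L_+v=0$ that tends to zero, and so it vanishes. Hence \eqref{E:h} has a unique solution in $Z$, with a uniform bound.

Let $w(\zeta)=\e^{-5/4}w_{9/4}(\e\zeta)$. Then $w=(1+|\zeta|)^{5/4}e^{-P|\zeta|}a(|\zeta|)$, where $a(0)=1$ and $0\le a'/a\le P/2$. By Proposition \ref{P:Q},
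\[
q*q=\big(2|\zeta|+O(\log(2+|\zeta|))\big)e^{-P|\zeta|}.
\]
Let $\zeta\to+\infty$. The part of $q*q*w$ coming from outside $[0,\zeta]$ is $O(\zeta w)$, and so is $Tw$. Since $a$ is nondecreasing, the bound $|h|\le w$ implies
\[
|\mathcal Kh|\le\Big(6\int_0^1(1-t)t^{5/4}dt+o(1)\Big)w=\Big(\frac{32}{39}+o(1)\Big)w ,
\]
uniformly in $\e$ and $\kappa$.

So there is a fixed $\zeta_0$ such that $1_{|\zeta|\ge\zeta_0}\mathcal K$ is a contraction both on $wL^\infty$ and on $Z$. We already control $h$ on $|\zeta|\le\zeta_0$. The Neumann series then gives the estimate for $m=0$. For the derivatives, differentiate \eqref{E:h} and let the derivatives fall on $q$.
\end{proof}

The other harmonics are resonant, and we cut them off before the resonance. All cutoffs are smooth and even. For $k\ge5$, let $\chi_k$ be one fixed function, equal to $1$ on $[0,3]$ and to $0$ beyond $4$. Let $\chi_3$ equal $1$ on $[0,\mu-2M\e]$ and $0$ beyond $\mu-M\e$, with $\chi_3^{(j)}=O(\e^{-j})$. Here $M$ is a large constant depending only on $d$. We solve
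\begin{equation}\label{E:vk}
(\mu_k^2-\xi^2-T)\hat v_k=-\chi_k\hat F_k,\qquad k\ge3,
\end{equation}
by a Neumann series in $T$. This operator preserves supports of the form $[-\xi_0,\xi_0]$, and on $[-4,4]$ it has norm $O(\e)$. For $k\ge5$ we get $\|v_k\|_{9/4}\le Ck^{-2}\|F_k\|_{9/4}$.

For $k=3$ let
\[
\sigma(\xi)=(\e+\mu-|\xi|)^{-1},\qquad |\xi|\le\mu .
\]
On the support of $\chi_3$ we have $|\mu_3^2-\xi^2|^{-1}\le\sigma\le(M\e)^{-1}$. Also $\sigma(\eta)\le\sigma(\xi)(1+|\eta-\xi|/\e)$, so $T(\sigma w_{9/4})\le C\e\sigma w_{9/4}$. The series therefore converges with ratio $C/M$. After differentiating \eqref{E:vk} we obtain
\begin{equation}\label{E:v3}
|(\e\pa_\xi)^j\hat v_3|\le C\sigma w_{9/4}\|F_3\|_{9/4},\qquad j\le m .
\end{equation}

Given $F=(F_k)$, set $v_1=L^{-1}F_1$ and $v=\sum v_k\cos k\tau$. Let $\chi_0$ equal $1$ on $[0,2]$ and $0$ beyond $\frac52$. We separate the nearly singular part of $v$:
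\[
v^\sharp=(1-\chi_0(D))v_3\cos3\tau,\qquad v^\flat=v-v^\sharp .
\]
Then $\|v^\flat\|_{9/4}\le C\|F_1\|_{17/4}+C\sum_{k\ge3}\|F_k\|_{9/4}$.

\begin{lemma}\label{L:sharp}
$\|Vv^\sharp\|_{17/4}\le C\|V\|_{3/2}\|F_3\|_{9/4}$.
\end{lemma}

\begin{proof}
We estimate $e^{\varphi(\xi)}\int_{2\le|\eta|\le\mu}w_{3/2}(\xi-\eta)\sigma(\eta)e^{-\varphi(\eta)}d\eta$ for $\xi\ge0$. Negative $\eta$ contribute $O(e^{-c/\e}\langle\xi\rangle^{-2})$. The range $\eta>\xi$ contributes
\[
O\Big(\e^{-1}\int_0^\infty(\e+t)^{1/2}e^{-Pt/\e}dt\Big)=O(\e^{1/2}),
\]
and only $O(e^{-c/\e})$ if $\xi\le1$.

Let now $2\le\eta\le\xi$, and put $t=(\xi-\mu)_+$. Then $(\e+\xi-\eta)^{1/2}\le\sigma(\eta)^{-1/2}+t^{1/2}$, and $\varphi(\eta)+\varphi(\xi-\eta)-\varphi(\xi)\ge\e^{-1/2}\min(t,2)$. This range contributes at most
\[
C(1+\xi)^{-5/2}\big(1+t^{1/2}|\log\e|\big)e^{-\e^{-1/2}\min(t,2)}\le C(1+\xi)^{-2}.\qedhere
\]
\end{proof}

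\subsection{The fixed point argument}\label{SS:fix}

Put $u^\flat=U\cos\tau+v^\flat$ and $\NN=g(u^\flat)+g'(u^\flat)v^\sharp$. Define
\begin{equation}\label{E:Phi}
\Phi_1(F)=\Pi_1\NN-\tfrac14U^3-\tfrac34U^2v_1,\qquad \Phi_k(F)=\Pi_k\NN\quad(k\ge3).
\end{equation}
We use the norm $\|F\|=\|F_1\|_{17/4}+A_0\sum_{k\ge3}\|F_k\|_{9/4}$.

\begin{prop}\label{P:fix}
If $A_0$ and then $\kappa$ are large, $\Phi$ is a $\frac12$-contraction of the ball $\|F\|\le\kappa^{-1/2}$. Its fixed point has norm $O(\kappa^{-3/4})$.
\end{prop}

\begin{proof}
On this ball $u^\flat$ obeys the bounds \eqref{E:U}. In particular $\|u^\flat\|_{1/2}$ is small, so Lemma \ref{L:prod} lets us sum the power series. It gives
\[
\|g(u^\flat)\|_{9/4}\le C\|u^\flat\|_{3/4}^3\le C\kappa^{-3/4},\qquad \|f(u^\flat)\|_{17/4}\le C\|u^\flat\|_{17/20}^5\le C\kappa^{-3/4},
\]
and
\[
\|g'(u^\flat)\|_{3/2}+\|f'(u^\flat)\|_2+\|g''(u^\flat)\|_{1/2}\le C\kappa^{-1/2}.
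\]
With Lemma \ref{L:sharp}, the components $k\ge3$ have Lipschitz constant $O(\kappa^{-1/2})$. For the first component,
\begin{equation}\label{E:Phi1}
\Phi_1=\tfrac14U^2v_3^\flat+\Pi_1\Big[U\cos\tau\,(v^\flat)^2+\tfrac13(v^\flat)^3+f(u^\flat)+g'(u^\flat)v^\sharp\Big].
\end{equation}
The bracket has Lipschitz constant $O(\kappa^{-1/2})$ into $X_{17/4}$, and the first term has Lipschitz constant $O(1/A_0)$. Finally $\|\Phi(0)\|\le CA_0\kappa^{-3/4}$.
\end{proof}

We now fix $\kappa$, and allow constants to depend on it. Let $F$ be the fixed point, which is the same for $m=0$ and $m=100$. Set $u^a=u^\flat+v^\sharp$. Since $\Delta U-\e^2U+\frac14U^3=0$,
\begin{equation}\label{E:res}
\RR=\sum_{k\ge3}(1-\chi_k(D))F_k\cos k\tau+\big(g(u^a)-\NN\big).
\end{equation}
Fourier inversion, with $100$ integrations by parts, gives item (1) of Theorem \ref{T:app}. It also gives $|v^\sharp|_1\le Ce^{-2P/\e}\langle\e r\rangle^{-100}$. So the last term in \eqref{E:res}, which is quadratic in $v^\sharp$, is $O(e^{-4P/\e}\langle\e r\rangle^{-100})$. The other terms have spectrum in $|\xi|\ge3$ for $k\ge5$, and in $|\xi|\ge\mu-2M\e$ for $k=3$. This proves item (2).

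\section{The inner equation: Proof of Proposition \ref{P:inner}}\label{S:inner}

We repeat Section \ref{S:app} at $\e=0$, with $m=0$, for functions on $[0,\mu)$. The weight $e^{-\varphi}$ is replaced by $e^{\kappa\xi}$, and $\hat U$ by the constant $2\sqrt2$. The operator $T$ and the cutoffs $\chi_k$, $k\geq3$, are dropped. The operator $L$ becomes
\[
L^0h=\xi^2h-6\int_0^\xi(\xi-\eta)h(\eta)d\eta .
\]
A Neumann series inverts $L^0$ from $\xi^{a+2}e^{\kappa\xi}L^\infty$ to $\xi^ae^{\kappa\xi}L^\infty$, for every $a>1$. The proofs of Lemmas \ref{L:prod} and \ref{L:sharp} reduce to the range $0\le\eta\le\xi<\mu$. So Proposition \ref{P:fix} yields a fixed point $F^0$ of norm $O(\kappa^{-3/4})$.

Let $B=B^\flat+B^\sharp$ be the function corresponding to $u^\flat+v^\sharp$. A convolution with two factors $B^\sharp$ vanishes for $\xi<4$. Hence $\NN$ becomes exactly $G=g^*(B)$, and $B$ solves the equations in \eqref{E:inner}. As $B^\flat$ is bounded, $G=O(\xi^2)$. Then $B_k=O(\xi^2)$ for $k\ge3$, and \eqref{E:Phi1} gives $F_1^0=O(\xi^4)$. Inverting $L^0$ with $a=2$, we get
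\begin{equation}\label{E:Bbound}
|B^\flat-2\sqrt2\cos\tau|_1\le C\xi^2,\qquad |B^\sharp|_1\le C/(\mu-\xi).
\end{equation}

The same estimates hold on every ray of the disc $|\xi|<\mu$, because $|k^2-1-\xi^2|\ge k^2-1-|\xi|^2$. The iterates starting from zero are holomorphic, so $B$ is holomorphic. Its Taylor coefficients are determined recursively, since $L^0\xi^j\ne0$ for $j\ge2$. This gives uniqueness.

Finally let $V=g'^*(B)$. It vanishes at $0$ and is Lipschitz on $[0,2]$. We have
\begin{equation}\label{E:Gsplit}
G=g^*(\chi_0B)+V*\big((1-\chi_0)B\big).
\end{equation}
The first term is Lipschitz, because $\chi_0B$ has bounded variation. By \eqref{E:Bbound}, the derivative of the second is $O(1+|\log(\mu-\xi)|)$. The other rays are identical. \qed

\section{Matching estimates: Proof of Theorem \ref{T:app}(3),(4)}\label{S:match}

Write $\check u(\xi)=e^{P\xi/\e}\hat u(\xi)$ for $\xi\in\R$. Products still become convolutions, and $T$ becomes
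\[
\check Tb(\xi)=(d-1)\int_\xi^\infty e^{-P(\eta-\xi)/\e}\eta\,b(\eta)\,d\eta .
\]
By evenness, $\check u(-\xi)=e^{-2P\xi/\e}\check u(\xi)$. So negative frequencies matter only within $O(\e)$ of the origin.

\subsection{Convergence to the inner solution}

Let $u$ be bounded in $X_1$ and let $n\ge1$. We say that $u$ \emph{has limit $A$ of order $n$} if
\[
|A|\le C\xi^{n-1},\qquad |\check u-A|\le C\e^{3/4}\lambda^{n-7/4}\qquad\text{on }[0,\mu].
\]
By Proposition \ref{P:Q}, $U$ has limit $2\sqrt2$ of order $1$.

If $u,u'$ have limits $A,A'$ of orders $n,n'$, then $uu'$ has limit $A*A'$ of order $n+n'$. Indeed, on $0\le\eta\le\xi$ we replace one factor at a time. The rest of the convolution is $O(\e^n\lambda^{n'-1}+\e^{n'}\lambda^{n-1})$, as in Lemma \ref{L:prod}. This rule extends to the power series of Section \ref{SS:fix}, since each further factor costs only its small norm in $X_{1/2}$.

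\begin{lemma}\label{L:match}
The function $v^\flat$ has limit $B^\flat-2\sqrt2\cos\tau$ of order $3$. Moreover,
\begin{align}
\check F_3(\xi)&=G_3(\xi)+O(\e^{3/4})&&\text{for }0\le\xi\le\mu,\label{E:F3a}\\
\check F_3(\xi)&=K+O(\e^{3/4}|\log\e|)&&\text{for }|\xi-\mu|\le\e^{3/4}.\label{E:F3b}
\end{align}
\end{lemma}

\begin{proof}
Take $m=0$. Let $F'$ have Fourier transform $e^{-P|\xi|/\e}F^0(|\xi|)$ for $|\xi|\le\mu$, and $\hat F$ for $|\xi|>\mu$. It lies in the ball of Proposition \ref{P:fix}. Let $v'$ be the function associated with it. Since $F-F'$ has spectrum in $[-\mu,\mu]$, the contraction property gives
\begin{equation}\label{E:compare}
\|F-F'\|\le2\big\|1_{|D|\le\mu}\big(\Phi(F')-F'\big)\big\| .
\end{equation}
We show that the right side is $O(\e^{3/4})$.

By \eqref{E:vk} and \eqref{E:v3}, on $[0,\mu]$,
\[
\sum_{k\ge5}|\check v_k'-B_k|\le C\e\lambda^{5/4},\qquad |\check v_3'-\chi_3B_3|\le C\e\lambda^{5/4}\sigma^2 .
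\]
For $k=1$, let $h$ have spectrum in $[-\mu,\mu]$, with $\check h=B_1-2\sqrt2$ on $[0,\mu]$. The product rule and the identity $L^0\check h=F_1^0$ give $F_1'-Lh=E_1+E_2$. Here $\|E_1\|_{17/4}\le C\e^{3/4}$, while $E_2$ is bounded in $X_{17/4}$ and has spectrum in $|\xi|\ge\mu$.

Define $e$ by $\hat e=\xi^{-2}\hat E_2$. Then $\|Le-E_2\|_{17/4}\le C\e$. For the potential term, this follows from the change of slope of $\varphi$ at $\mu$ and from $\int_0^\infty(\e+t)(1+t)^2e^{-t/\sqrt\e}dt=O(\e)$. The other terms are immediate. By Lemma \ref{L:one}, $\|v_1'-h-e\|_{9/4}\le C\e^{3/4}$. We conclude that $v'^\flat$ has limit $B^\flat-2\sqrt2\cos\tau$ of order $3$.

The terms of $\Phi_k(F')$ that do not contain $v'^\sharp$ have order at least $3$. For $k=1$ they have order at least $5$, by \eqref{E:Phi1}. They therefore differ from their inner counterparts by $O(\e^{3/4}\lambda^{5/4})$ and $O(\e^{3/4}\lambda^{13/4})$, respectively. These are the bounds required in \eqref{E:compare}.

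The remaining term $g'(u'^\flat)v'^\sharp$ is exponentially small for $\xi\le1$. Its first factor has a limit of order $2$, equal to $V$ on $[0,2]$. Replacing the factor by this limit costs $O(\e^{3/4})$, as in the proof of Lemma \ref{L:sharp}. Replacing $\check v'^\sharp$ by $B^\sharp$ then costs at most
\[
C\int_2^\xi(\xi-\eta)\Big(\e\sigma(\eta)^2+\frac{1-\chi_3(\eta)}{\mu-\eta}\Big)d\eta\le C\e|\log\e| .
\]
Thus $\|F-F'\|\le C\e^{3/4}$. The first assertion and \eqref{E:F3a} follow.

For \eqref{E:F3b}, extend $B^\flat$ by zero. On $(-\infty,\mu+2\e^{3/4}]$, the difference $\check u^\flat-B^\flat$ is bounded and has $L^1$ norm $O(\e^{3/4})$. Larger frequencies affect a convolution at $\xi\le\mu+\e^{3/4}$ only together with negative ones, and contribute $O(\exp(-c\e^{-1/4}))$. Since $\|\check v^\sharp\|_{L^1}\le C|\log\e|$, we get
\[
\check\NN=g^*(B^\flat)+V*\check v^\sharp+O(\e^{3/4}|\log\e|),\qquad |\xi-\mu|\le\e^{3/4},
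\]
where only the positive frequencies of $v^\sharp$ are kept. As in \eqref{E:Gsplit}, the two main terms are Lipschitz, with constant $O(|\log\e|)$. Now use \eqref{E:F3a} at $\xi=\mu$.
\end{proof}

\subsection{The next order for the sine-Gordon equation}

Let $g$ be given by \eqref{sG}. Write $c=\cos\tau$ and $s=\sin\tau$. Let $p$ be the Laplace variable dual to $\xi$, and put $H=p^2+c^2$. The Laplace transform of \eqref{E:inner} is $\phi_{pp}+\phi_{\tau\tau}+\phi=g(\phi)$, and $\phi=2\sqrt2\arctan(c/p)$ solves it. Therefore
\[
B=2\sqrt2\,\sin(\xi c)/\xi .
\]
This function is entire. So $K=0$ and $G_3'(\mu)=2\mu B_3(\mu)$.

Here $g'(\phi)=8c^2p^2/H^2$. The linearized equation $\psi_{pp}+\psi_{\tau\tau}+\psi=g'(\phi)\psi$ has the solution
\[
\psi=E+\frac{c^2E-pE_p-csE_\tau}{4H},\qquad E=e^{\mu p}\cos3\tau .
\]
This can be checked by substitution. The solution comes from \cite{De}, and is also used in \cite{GGSZ}. The function $e^{-\mu p}\psi-\cos3\tau$ is the Laplace transform of
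\[
\Psi=\tfrac14\big[(c\cos3\tau+3s\sin3\tau)\sin(\xi c)-\mu\cos3\tau\cos(\xi c)\big].
\]
Define
\[
\ell(h)=\frac1\pi\int_0^{2\pi}\!\!\int_{-\infty}^\mu\Psi(\mu-\xi,\tau)h(\xi,\tau)\,d\xi\,d\tau,\qquad \mathcal L\beta=(-\pa_\tau^2-1-\xi^2)\beta+V*\beta .
\]
The equation for $\psi$ says that $(-\pa_\tau^2-1-(\mu-\xi)^2)\Psi+V\cos3\tau+V*\Psi=0$. By Fubini's theorem,
\begin{equation}\label{E:adj}
\Pi_3(V*\beta)(\mu)=-\ell(\mathcal L\beta)
\end{equation}
for every locally integrable $\beta$ that decays rapidly at $-\infty$.

\begin{lemma}\label{L:sG}
For \eqref{sG} and $|\xi-\mu|\le\e^{3/4}$,
\[
\check F_3(\xi)=-\frac{(d-1)\e}P\,\ell(\xi B)+2\mu B_3(\mu)(\xi-\mu)+O(\e^{3/2}\log^2\e).
\]
Moreover $\ell(\xi B)+\mu B_3(\mu)=\mu I$, and $I>0$.
\end{lemma}

\begin{proof}
Let $b=\check u^a$ and $\beta=b-B1_{\xi>0}$. By \eqref{E:F3a}, $|\check F_3|\le C(\e^{3/4}+\mu-\xi)$ on $[0,\mu]$. The Neumann series for \eqref{E:vk} then gives $|b_3|\le C(1+\e^{3/4}\sigma)$. Hence $\check Tb_3=O(\e^{3/4})$ and $|\beta_3|\le C\e^{3/4}\sigma$ there. With Lemma \ref{L:match}, we obtain
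\[
\|\beta\|_{L^1(-\infty,\mu+2\e^{3/4})}\le C\e^{3/4}|\log\e| .
\]

For $\xi\le\mu+\e^{3/4}$, the terms with two factors $\check v^\sharp$ are exponentially small. Also, in a convolution of at least three factors, one factor is evaluated below $1$, where it is bounded. Therefore, on this range,
\begin{equation}\label{E:Nexp}
\check\NN=G+V*\beta+O(\e^{3/2}\log^2\e).
\end{equation}
The error is exponentially small, and rapidly decaying, for $\xi\le-1$.

On $(-\infty,\mu]$, up to exponentially small terms, the equation for $b$ is
\[
(-\omega^2\pa_\tau^2-1-\xi^2)b-\check Tb+\check\NN=(1-\chi_3)\check F_3\cos3\tau .
\]
The right side has $L^1$ norm $O(\e^{7/4})$. The term $\e^2\pa_\tau^2b$ contributes $O(\e^2)$ to $\ell$, after integration by parts in $\tau$. Finally, $\check Tb=\frac{(d-1)\e}P\xi B+O(\e^{3/2})$ in $L^1$. Subtracting \eqref{E:inner}, we find
\[
\ell(\mathcal L\beta)=\frac{(d-1)\e}P\,\ell(\xi B)+O(\e^{3/2}\log^2\e).
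\]
The function $V*\beta$ has Lipschitz constant $O(\e^{3/4}|\log\e|)$ near $\mu$. So \eqref{E:adj}, \eqref{E:Nexp} and Taylor's formula for $G_3$ give the expansion.

The Laplace transform of $\xi B$ is $\mu c/H$. Hence
\[
\ell(\xi B)+\mu B_3(\mu)=\mu\,[\psi c/H],\qquad\text{where } [h]=\frac1\pi\int_0^{2\pi}\frac1{2\pi i}\oint_{|p|=2}h\,dp\,d\tau .
\]
Integrating by parts in $p$ and $\tau$,
\[
4[\psi c/H]=[c^3E/H^2]-\tfrac92[cE/H]-\tfrac12[sE_\tau/H].
\]
By the Jacobi--Anger expansion, with all Bessel functions evaluated at $\mu$,
\[
[cE/H]=-2J_3,\qquad [c^3E/H^2]=\mu J_3'-J_3,\qquad [sE_\tau/H]=6\int_0^\mu J_0-12J_1-6J_3 .
\]
The identities $\mu J_3'=\mu J_2-3J_3$ and $\int_0^\mu J_0=2\sum_{j\ge0}J_{2j+1}$ now give \eqref{E:I}. The power series show that $J_2(\mu)\ge\frac13$, $J_3(\mu)>0$ and $\sum_{j\ge2}|J_{2j+1}(\mu)|\le0.05$. Thus $I>0$.
\end{proof}

\subsection{The obstruction}

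By Lemmas \ref{L:match} and \ref{L:sG}, we have $\check F_3=a_0+a_1(\xi-\mu)+O(\vartheta)$ for $|\xi-\mu|\le\e^{3/4}$. In general $(a_0,a_1,\vartheta)=(K,0,\e^{3/4}|\log\e|)$. For \eqref{sG}, $a_0=O(\e)$ and $\vartheta=\e^{3/2}\log^2\e$. Let $\RR_*$ have Fourier transform
\[
(1-\chi_3)e^{-P|\xi|/\e}\big(a_0+a_1(|\xi|-\mu)\big).
\]
From \eqref{E:res} and the bound on $F_3$ with $m=100$,
\[
|\RR_3-\RR_*|\le C\e e^{-\mu P/\e}\min(\vartheta,\langle\e r\rangle^{-100}).
\]
Hence
\[
\int_0^\infty|\RR_3-\RR_*|r^\nu dr\le C\Theta\vartheta^{0.98},\qquad \int_0^\infty|\RR_*|r^\nu dr\le C\Theta(|a_0|+\e|a_1|).
\]
For $d=1,2,3$, the integral $\int_0^\infty\RR_*\sk_3r^\nu dr$ equals respectively
\[
\pi\hat\RR_*(\mu_3),\qquad -\sqrt{2\pi\mu_3}\int_{\mu_3}^\infty\frac{\hat\RR_*'(\xi)\,d\xi}{\sqrt{\xi^2-\mu_3^2}},\qquad -\pi\hat\RR_*'(\mu_3).
\]
The second formula is the Mehler--Sonine representation of $J_0$. Since $\mu_3=\mu+O(\e^2)$, the cutoff $\chi_3$ vanishes on $[\mu_3,\infty)$, and all three expressions are
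\[
\pi\Theta\Big(a_0-\frac{\nu\e}Pa_1+O(\e|a_0|+\e^2|a_1|)\Big).
\]
This gives item (3). For \eqref{sG}, Lemma \ref{L:sG} gives $a_0-\nu\e a_1/P=-(d-1)\e\mu I/P$, which is item (4). \qed

\section{Oscillons with exponentially small tails: Proof of Theorem \ref{T:main}}\label{S:tails}

Let $d\in\{2,3\}$. We first record the linear estimates on $\mathbb B_R$.

If $\e R$ is large, every bounded radial $h$ satisfies
\begin{equation}\label{E:Dir}
\sup_{r\le R}\,(\e^{-1}+r)^\nu|h|\le C\Big(\e^{-2}\sup_{r\le R}r^\nu|Lh|+R^\nu|h(R)|\Big).
\end{equation}
To see this, pass to $y=\e x$. Apply the maximum principle for $1-\Delta$ with the barrier $(1-\Delta)^{-1}|y|^{-\nu}$, which is comparable to $\langle y\rangle^{-\nu}$. This gives the estimate with the extra term $\sup|y|^\nu Q^2|h|$ on the right. If that term could not be removed, a limit of normalized counterexamples would be a nonzero decaying radial solution of $L_+h=0$. By \eqref{E:Dir}, the radial Dirichlet problem for $L$ is uniquely solvable.

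For $k\ge3$, put $\ck_k=-\sqrt{\pi\mu_kr/2}\,Y_0(\mu_kr)$ if $d=2$, and $\ck_k=\cos\mu_kr$ if $d=3$. Here $Y_0$ is the Bessel function of the second kind. The functions $\sk_k$ and $\ck_k$ are uniformly bounded. The bounded radial solutions of $(\Delta+\mu_k^2)w_k=-S_k$ on $\mathbb B_R$ are
\begin{equation}\label{E:var}
r^\nu w_k=\gamma_k\sk_k+\frac{\ck_k}{\mu_k}\int_0^r\sk_kS_k\,t^\nu dt+\frac{\sk_k}{\mu_k}\int_r^R\ck_kS_k\,t^\nu dt,\qquad \gamma_k\in\R .
\end{equation}
With $\delta_k=\mu_k^{-1}\int_0^R\sk_kS_kt^\nu dt$, we have, uniformly in $k$,
\begin{equation}\label{E:amp}
R^{2\nu}\big(w_k(R)^2+\mu_k^{-2}w_k'(R)^2\big)=(1+O(R^{-1}))(\gamma_k^2+\delta_k^2).
\end{equation}

Write $u=u^a+w$. Then \eqref{KG} becomes $(\Delta+\mu_k^2)w_k=-S_k$, where
\[
S=Ww+\RR,\qquad W=\int_0^1g'(u^a+tw)\,dt .
\]
For $R\ge R_\e$, items (1) and (2) of Theorem \ref{T:app} show that $\AAA_{u^a}(R)$, $\int_R^\infty|\RR|_1r^\nu dr$ and $\e^{-2}\sup r^\nu|\RR_1|$ are all $O(\e\alpha_\e)$.

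\medskip\noindent{\bf The lower bound.} Let $u$ be a symmetric $\rho$-oscillon on $\mathbb B_R$. By Definition \ref{D:osc},
\begin{equation}\label{E:W}
\int_0^R\sup_\tau|W|\,dr\le C\e,\qquad \sup|W-U^2\cos^2\tau|\le C(\rho+\e)\e^2 .
\end{equation}
Let $\Omega=\sup_rr^\nu\|w(r,\cdot)\|_{L^2_\tau}$. Let $\Omega'$ be the same quantity for the harmonics $k\ge3$ only. From \eqref{E:var}--\eqref{E:W}, Minkowski's inequality and \eqref{E:Malpha},
\[
\Omega'\le C\big(\AAA_w(R)+\e\Omega+\alpha_\e\big).
\]
The first harmonic satisfies $Lw_1=\frac14U^2w_3+\Pi_1[(W-U^2\cos^2\tau)w]+\RR_1$. So \eqref{E:Dir} gives
\[
\sup r^\nu|w_1|\le C\big(\Omega'+(\rho+\e)\Omega+\AAA_w(R)+\alpha_\e\big).
\]
For small $\rho$ and $\e$, these two estimates give $\Omega\le C(\AAA_w(R)+\alpha_\e)$. Therefore
\[
(1+CR^{-1})\AAA_w(R)\ge|\delta_3|\ge|\MM|/\mu_3-C\e\big(\AAA_w(R)+\alpha_\e\big).
\]
Item (1) follows from \eqref{E:Malpha}.

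\medskip\noindent{\bf The upper bound.} Let $R=R_\e$. We impose $w_1(R)=0$ and $\gamma_k=0$ for all $k\ge3$. Since $|\sk_k(r)|\le C(\mu_kr)^\nu$ and $\nu\le1$, formula \eqref{E:var} gives $\langle r\rangle^\nu|w_k|\le C\int_0^R|S_k|t^\nu dt$.

We solve by contraction in the norm $\sum_k\sup\langle r\rangle^\nu|w_k|$, with a large fixed weight on the harmonics $k\ge3$. We work on a ball of radius $C\alpha_\e$. The linear terms obey the estimates above, with $\rho=0$. The nonlinear terms have Lipschitz constant $O(R_\e\alpha_\e)$, which is exponentially small.

The fixed point gives a solution with $\|w\|_{L^2(\mathbb B_R;\ell^1)}\le C\alpha_\e R^{1/2}$, so it is a $\rho$-oscillon for small $\e$. It has $\delta_3=\MM/\mu_3+O(\e\alpha_\e)$ and $\sum_{k\ge5}|\delta_k|=O(\e\alpha_\e)$. Now \eqref{E:amp} and \eqref{E:Malpha} give item (2). \qed

\section{Non-existence of small breathers: Proof of Theorem \ref{T:1}}\label{S:non}

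We show that a $\rho$-oscillon on $\R^d$ is symmetric after a translation. Let $p=\frac{2(d+1)}{d-1}$. We use the uniform resolvent estimate of Kenig, Ruiz and Sogge \cite{KRS} (see \cite{Fr} for $d=2$):
\[
\|(-\Delta-z)^{-1}h\|_{L^p}\le C|z|^{-1/(d+1)}\|h\|_{L^{p'}},\qquad z\notin[0,\infty).
\]
The Laplacian has no eigenvalues. So for $w\in H^2$ we may let $z$ tend to $\mu_k^2$, and obtain
\begin{equation}\label{E:KRS}
\|w\|_{L^p}\le C\|(\Delta+\mu_k^2)w\|_{L^{p'}},\qquad |k|\ge2 .
\end{equation}

Call $u$ \emph{centered} if it is orthogonal, in $L^2$ of $(x,\tau)$, to $U\sin\tau$ and to every $\pa_jU\cos\tau$. By the implicit function theorem in the variables $(y,\tau)$, every $\rho$-oscillon on $\R^d$ has a translate that is a centered $C\rho$-oscillon.

\begin{lemma}\label{L:uniq}
For small $\rho$ and $\e$, there is at most one centered $\rho$-oscillon on $\R^d$.
\end{lemma}

\begin{proof}
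The difference $w$ of two of them solves $(\omega^2\pa_\tau^2-\Delta+1)w=Ww$, where
\[
\sup|W-U^2\cos^2\tau|\le C(\rho+\e)\e^2,\qquad \|W\|_{L_x^{(d+1)/2}L_\tau^\infty}\le C\e^{2/(d+1)} .
\]
Write $w=w_0+w_c\cos\tau+w_s\sin\tau+w'$, where $w'$ contains the harmonics $|k|\ge2$. Each harmonic lies in $H^2$. Let $\|\cdot\|$ be the norm of $L_x^pL_\tau^2$, which is finite for $w$.

As $p'\le2\le p$, Minkowski's inequality lets us sum \eqref{E:KRS} in $k$. With H\"older's inequality this gives $\|w'\|\le C\e^{2/(d+1)}\|w\|$. Inverting $1-\Delta$ gives $\|w_0\|\le C\e^2\|w\|$.

In the variable $y$, the components $w_c$ and $w_s$ solve equations with the operators $L_+$ and $L_-$, and they are orthogonal to the kernels. By the Fredholm alternative in $L^p$,
\[
\|w_c\|+\|w_s\|\le C\big(\|w'\|+(\rho+\e)\|w\|\big).
\]
Hence $w=0$.
\end{proof}

The class of centered $\rho$-oscillons is invariant under orthogonal transformations of $x$, under $\tau\mapsto-\tau$, and under $u(x,\tau)\mapsto-u(x,\tau+\pi)$. By Lemma \ref{L:uniq}, a centered oscillon $u$ on $\R^d$ is therefore symmetric.

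After decreasing $\rho$, Theorem \ref{T:main}(1) applies to its restriction to every large ball. It gives $\AAA_u(R)\ge\alpha_\e/2$ for all $R\ge R_\e$. On the other hand, the equation gives $\|\nabla u_k\|_2^2\le\mu_k^2\|u_k\|_2^2+\|u_k\|_2\|\Pi_kg(u)\|_2$ for $k\ge3$. Since $u\in L^2$, it follows that $\int^\infty\AAA_u(R)^2dR<\infty$. This is a contradiction.

The last sentence of Theorem \ref{T:1} follows from Theorem \ref{T:Stokes}, and from the fact that $\{\Cin\ne0\}$ is open and dense in $\mathcal F$ \cite[Theorem 1.4]{GGSZ}. \qed

\section{The Stokes constant: Proof of Theorem \ref{T:Stokes}}\label{S:Stokes}

\subsection{The formula for the Stokes constant}

Let $d=1$, so that $Q=\sqrt2\sech$ and $P=\pi/2$. We recall \cite[Theorem 1.3(2)]{GGSZ}, for the first resonance. There are solutions $u^s$ and $u^u(x,\tau)=u^s(-x,\tau)$ of \eqref{KG}, made of odd sines of $\tau$, with the following properties. On $x\ge0$, both $u^s-U\sin\tau$ and its $x$-derivative are $O(\e^3\sech\e x)$. The first harmonic of $\pa_xu^s$ vanishes at $x=0$. Finally,
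\begin{equation}\label{E:GGSZ}
i\pa_x(u^u-u^s)(0,\tau)=4\sqrt2\,e^{-\sqrt2\pi/\e}\big(\Cin\sin3\tau+o(1)\big).
\end{equation}
The small parameter in \cite{GGSZ} is our $\e/\omega$, which does not affect this formula.

Let $w=u^s(x,\tau+\frac\pi2)-u^a$ on $x\ge0$. As in Section \ref{S:tails}, $w_k''+\mu_k^2w_k=-\Pi_k(Ww+\RR)$, and \eqref{E:W} holds with $\rho=0$. For $k\ge3$ we integrate from $+\infty$. For $k=1$ we use $w_1'(0)=0$ and the invertibility of $L_+$ on even bounded functions. Theorem \ref{T:app} then gives $\sup_x\|w\|_{L^2_\tau}\le C\Theta$.

Multiply the equation for $w_3$ by $\cos\mu_3x$ and integrate. This gives
\[
w_3'(0)=\MM+O(\e\Theta)=\pi\Theta(K+o(1)).
\]
The function $u^a$ is even in $x$, and $\sin3(\tau+\frac\pi2)=-\cos3\tau$. So the coefficient of $\sin3\tau$ on the left of \eqref{E:GGSZ} is $2iw_3'(0)$. This proves \eqref{E:CK}.

Write $G_3(\xi)=\sum_l\gamma_l\xi^{l-1}/(l-1)!$. By Proposition \ref{P:inner}, $G_3$ is H\"older continuous of every exponent less than $1$ on the closed disc $|\xi|\le\mu$. By Bernstein's theorem, its Taylor series converges absolutely at $\mu$.

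The substitutions $\xi^{l-1}/(l-1)!\mapsto(iz)^{-l}$ and $\tau\mapsto\tau-\frac\pi2$ take $B$ to the formal solution $\phi$. Hence $\beta_{3,l}=i^{-l}\gamma_l$, and \eqref{E:conj} is the same as \eqref{E:CK}.

\subsection{The cubic equation}

Let $f=0$. Put $x=\xi/\mu\in[0,1)$ and $B=2\sqrt2(\cos\tau+\beta)$. Convolutions are now taken in $x$, and $\JJ h=\int_0^xh$. With $n=-(1-x^2)\beta_3$, problem \eqref{E:inner} reads
\begin{align}
x^2\beta_1&=2\JJ^2(3\beta_1+\beta_3)+e_1,\label{E:c1}\\
n&=\tfrac13x^2+2\JJ^2(\beta_1+2\beta_3+\beta_5)+e_3,\label{E:c3}\\
\big(x^2-\tfrac{k^2-1}8\big)\beta_k&=2\JJ^2(\beta_{k-2}+2\beta_k+\beta_{k+2})+e_k,\qquad k\ge5,\label{E:c5}
\end{align}
where $e=8\cos\tau\,\JJ(\beta*\beta)+\frac83\beta^{*3}$. Also $K=16\sqrt2\,n(1)$. Let $\Sigma=\sum_{k\ge5}|\beta_k|$. We claim that on $(0,1)$
\begin{equation}\label{E:boot}
|n|<\tfrac13x^2,\qquad |\beta_1|<\tfrac14x^2,\qquad \Sigma<\tfrac18x^4 .
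\end{equation}
This holds near $0$, because $n=\frac13x^2-\frac7{54}x^4+O(x^6)$, $\beta_1=-\frac19x^2+O(x^4)$ and $\Sigma=\frac1{54}x^4+O(x^6)$. We assume \eqref{E:boot} with weak inequalities on an interval $[0,x_*]$, and recover the strict ones there.

\medskip\noindent{\bf The nonlinear terms.} Let $h=x^2/(1-x^2)$. Then $|\beta_3|\le\frac13h$ and $|\beta|_1\le\frac7{12}h$. If $y+z=x$, we have
\[
(1-y^2)(1-z^2)\ge1-x^2+2yz\ge2yz/x^2 .
\]
So $h*h\le x^5/12$. Using $(x-y)/(1-y^2)\le x$, we also get $h^{*3}\le x^8/1260$. Therefore $|e|_1\le x^6/25$.

\medskip\noindent{\bf The harmonics $k\ne3$.} The operator $6x^{-2}\JJ^2$ is positive, and multiplies $x^{2j}$ by $6/((2j+1)(2j+2))$. The Neumann series for \eqref{E:c1} gives
\[
|\beta_1|\le\sum_{j\ge1}\frac{x^{2j}}{3(2j-1)(j+2)}+\frac{x^4}{20}\le\Big(\frac{4\log2+3}{30}+\frac1{20}\Big)x^2<\frac{x^2}4 .
\]
Next, $\JJ^2h\le(\log2-\frac12)x^4\le x^4/5$. Summing \eqref{E:c5}, we get
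\[
2\Sigma\le2\JJ^2(|\beta_3|+4\Sigma)+|e|_1\le\big(\tfrac2{15}+\tfrac1{30}+\tfrac1{25}\big)x^4<\tfrac14x^4 .
\]

\medskip\noindent{\bf The third harmonic.} Let $\mathcal D=\pa_x^2+4/(1-x^2)$. By \eqref{E:c3},
\[
\mathcal D(n-e_3)=\tfrac23+2(\beta_1+\beta_5)-4e_3/(1-x^2),
\]
with zero data at $0$. The function $x(1-x^2)$ solves $Y''+6Y/(1-x^2)=0$ and is positive on $(0,1)$. By Sturm's comparison theorem, the forward Green function $\Gamma$ of $\mathcal D$ is therefore nonnegative. It is then concave in $x$, so $0\le\Gamma(x,y)\le x-y$.

Let $n_0$ solve $\mathcal Dn_0=\frac23$ with zero data. Since $(x-y)y^6/(1-y^2)\le y^5/2$,
\begin{equation}\label{E:nn0}
|n-n_0|\le\big(\tfrac1{24}+\tfrac1{120}+\tfrac1{25}+\tfrac1{75}\big)x^4<0.104\,x^4 .
\end{equation}
Explicitly, $n_0=\frac13\big(x^2-\sum_{j\ge2}y_jx^{2j}\big)$, where $y_2=\frac13$ and
\[
(2j+2)(2j+1)y_{j+1}=\big(2j(2j-1)-4\big)y_j .
\]
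So $0<2j(2j-1)y_j\le\frac83$ for $j\ge3$, and $\sum_{j\ge2}y_j\le\frac13+\frac83(\log2-\frac7{12})<0.627$. Hence
\[
0.124\,x^2\le n_0\le\tfrac13x^2-\tfrac19x^4 .
\]
With \eqref{E:nn0}, this gives $0.02\,x^2<n<\frac13x^2$.

By continuity, these bounds and \eqref{E:boot} hold on all of $(0,1)$. Thus $n(1)\ge0.02$, so $K>0$, and $\Cin(0)\ne0$ by \eqref{E:CK}. \qed

\end{document}
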